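\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[authoryear,round]{natbib}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\operatorname{P}}
\newcommand{\EE}{\operatorname{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\1}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Kramers' turnover problem in several dimensions\\ with application to H\'enon--Heiles potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Langevin particle in a one-dimensional well, Mel'nikov and Meshkov [J.\ Chem.\ Phys.\ (1986) 85, 1018--1027] derived the escape rate in the regime where friction and temperature are of the same order. We determine the sharp low-temperature asymptotics in this regime in every dimension $d\ge2$. The answer depends on the frictionless orbit that falls from the saddle point into the well. If this orbit does not return, which is the generic case, transition state theory is exact. If it does return, the transmission coefficient is a survival probability of an explicit Markov chain. A time-change formula shows that the Mel'nikov--Meshkov expression is then a lower bound, attained if and only if the orbit is reflectionless. For any other returning orbit in two dimensions, the Arrhenius prefactor typically has no limit: it oscillates periodically in the logarithm of the temperature. Moreover, Kramers' energy diffusion formula fails at all weaker frictions unless the orbit returns and is reflectionless. The results are applied to a family of H\'enon--Heiles potentials.
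\end{abstract}

\section{Introduction}
\label{sec:intro}

A standard model for a thermally activated event, such as a chemical reaction, is a particle that sits in a well of a potential $V$ on $\RR^d$ and exchanges energy with a heat bath. Its position and momentum $X_t=(q_t,p_t)$ solve the Langevin equation
\begin{equation}
\label{eq:sde}
  dq_t=p_t\,dt,\qquad dp_t=-\nabla V(q_t)\,dt-\gamma p_t\,dt+\sqrt{2\gamma\eps}\,dB_t,
\end{equation}
with friction $\gamma>0$, temperature $\eps>0$ and a standard Brownian motion $B$. At low temperature, the particle stays close to the bottom $m$ of the well for a long time. It then leaves over a saddle point, which we place at the origin, with $V(0)=0$. Counting every outward crossing of the saddle as an escape gives the rate of {\it transition state theory},
\begin{equation}
\label{eq:tst}
  k_\eps=\frac{\lambda}{2\pi}\Big(\frac{\det\nabla^2V(m)}{|\det\nabla^2V(0)|}\Big)^{1/2}e^{V(m)/\eps},
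\end{equation}
where $-\lambda^2$ is the negative eigenvalue of $\nabla^2V(0)$. Crossings may occur in clusters, however, so the true rate is $\kappa k_\eps$ for some {\it transmission coefficient} $\kappa$. This coefficient plays the part that the extremal index plays for a stationary time series.

For $d=1$, \citet{kramers} computed $\kappa$ in two regimes. For fixed friction, he found a value that tends to one as $\gamma\to0$. For $\gamma\ll\eps$, he found the {\it energy diffusion formula} $\kappa\sim\gamma S/\eps$, where $S$ is the action of the frictionless orbit that leaves the saddle and returns to it. The {\it turnover problem} asks what happens in between, when $\gamma/\eps\to\delta\in(0,\infty)$. Still for $d=1$, \citet{mm} showed by a formal calculation that $\kappa\to\Upsilon(\delta S)$, where
\begin{equation}
\label{eq:mm}
  \Upsilon(\Delta)=\exp\Big\{\frac1\pi\int_0^\infty\frac{\log(1-e^{-\Delta(x^2+1/4)})}{x^2+1/4}\,dx\Big\}
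  =\exp\Big\{-\sum_{j\ge1}\frac1j\operatorname{erfc}\Big(\frac{\sqrt{j\Delta}}2\Big)\Big\}.
\end{equation}
This function satisfies $\Upsilon(\Delta)\sim\Delta$ as $\Delta\to0$ and $\Upsilon(\Delta)\to1$ as $\Delta\to\infty$. \citet{pgh} extended the theory to friction with memory; see \citet{htb} for a survey.

In dimension $d\ge2$, the case of fixed friction is well understood. The formula of \citet{langer} was established for the small eigenvalues of the generator by \citet{hhs} and \citet{blm}, and for the mean transition time by \citet{lrs}. Weak friction is harder, since energy flows between the degrees of freedom and the frictionless motion may be chaotic. Assuming that this motion is ergodic, \citet{bb} argued that $\kappa$ is of order $\gamma\eps^{-d}$ for very small $\gamma$. \citet{hp} proposed an approximate multidimensional turnover theory. More recently, \citet{ghss} studied recrossings in nucleation problems and rederived \eqref{eq:mm} for one degree of freedom. To our knowledge, the asymptotics of $\kappa$ for $\gamma/\eps\to\delta$ have not been determined for general potentials in dimension $d\ge2$, even formally.

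Our first objective is to find these asymptotics, with no assumption of ergodicity or integrability. The second is to decide when the one-dimensional formulas remain correct. For a generic potential, we show that $\kappa\to1$ for every $\delta$, so that there is no turnover on this scale at all. A turnover does take place if the saddle has a homoclinic orbit, as is common for potentials with a symmetry. In that case, \eqref{eq:mm} underestimates the rate unless the orbit is reflectionless, and $\kappa$ may oscillate in $\log\eps$. Log-periodic rates are known for escape through an unstable limit cycle \citep{ms}. Here they arise for a system in thermal equilibrium with a single saddle point.

Our main tool is the limit of the process as seen from a typical crossing. In this limit, the energies at successive visits to the saddle differ by the steps of a Gaussian random walk. Let $(Y_j)_{j\ge0}$ and $(Y_{-j})_{j\ge0}$ be independent random walks that start at $0$ and have $N(-\Delta,2\Delta)$ steps. Then $(e^{Y_j})_{j\in\ZZ}$ obeys the time-change formula of \citet{bs} for a spectral tail process with index one. Equivalently \citep{ps}, the measure
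\begin{equation}
\label{eq:Q}
  Q=\int_\RR\PP[(x+Y_j)_{j\in\ZZ}\in\,\cdot\,]\,e^{-x}\,dx
\end{equation}
on $\RR^\ZZ$ is shift invariant. We use this invariance to move the time origin to the visit with the largest energy. The transmission coefficient then becomes the mean volume of a union of sets, and \eqref{eq:mm} is the contribution of the largest one.

Section~\ref{sec:method} introduces the unstable orbit and the limit chain. The asymptotics of the escape time are stated in Section~\ref{sec:theory}, and the limiting coefficient is studied in Section~\ref{sec:kappa}. Section~\ref{sec:application} treats H\'enon--Heiles potentials. All proofs are given in Section~\ref{sec:proofs}.

\section{Methodology}
\label{sec:method}

\subsection{The unstable orbit}

Let $d=n+1\ge2$ and $V\in C^\infty(\RR^d)$. Write $q=(q^0,\ldots,q^n)$, $x=(q,p)$ and $H(x)=V(q)+|p|^2/2$. The following conditions are in force throughout.
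\begin{description}
\item[(A)] We have $V(0)=0$, $\nabla V(0)=0$ and $\nabla^2V(0)=\operatorname{diag}(-\lambda^2,\omega_1^2,\ldots,\omega_n^2)$, with $\lambda,\omega_i>0$.
\item[(B)] The well $W$ is a bounded connected component of $\{V<0\}$ which coincides with $\{V<0,\,q^0>0\}$ near the origin. The only critical points of $V$ in $\overline W$ are the origin and a nondegenerate minimum $m$.
\end{description}
The Hamiltonian flow of $H$ has a one-dimensional unstable manifold at the origin. Let $\Gamma(t)=(q_\Gamma(t),p_\Gamma(t))$, $t\in\RR$, be the branch that starts into $\{q^0>0\}$, and let $\Gamma^{\mathrm{out}}$ be the other branch. The {\it escape time} is $\tau=\inf\{t\ge0:q_t\notin D\}$, for a set $D$ as follows.
\begin{description}
\item[(C)] The set $D\supset\overline W$ is bounded and open. Its closure contains no further critical point, $V>V(m)$ on $\overline D\setminus\{m\}$, and the position component of $\Gamma^{\mathrm{out}}$ leaves $\overline D$.
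\end{description}
Conditions (A) and (B) describe a well with a single lowest exit. Condition (C) holds for every sufficiently small open neighborhood of $\overline W$.

Near the saddle, we use the coordinates
\begin{equation}
\label{eq:linear}
  \xi=\frac{\lambda q^0+p^0}{\sqrt2},\qquad\eta=\frac{\lambda q^0-p^0}{\sqrt2},\qquad\zeta=(q^i,p^i)_{1\le i\le n}\in\RR^{2n}.
\end{equation}
The quadratic part of $H$ is $-\xi\eta+I(\zeta)$, where $I(\zeta)=\frac12\sum_{i=1}^n\{(p^i)^2+\omega_i^2(q^i)^2\}$ is the energy of the transverse oscillators. Their flow is denoted by $U(t)=e^{tJ}$. Let
\[
  S=\int_\RR|p_\Gamma(t)|^2\,dt\in(0,\infty]
\]
be the action of $\Gamma$. We call $\Gamma$ a {\it loop} if $\Gamma(t)\to0$ as $t\to+\infty$.

\begin{lemma}
\label{lem:orbit}
\begin{enumerate}[(i)]
\item The orbit $\Gamma$ is a loop if and only if $S<\infty$. In that case, the time origin can be chosen such that $\xi(\Gamma(-t))\sim c_*e^{-\lambda t}\sim\eta(\Gamma(t))$ as $t\to\infty$, for some $c_*>0$.
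\item Let $\Gamma$ be a loop, with this time origin. Every solution $y$ of the linearized flow along $\Gamma$ which is bounded as $t\to-\infty$ satisfies
\[
  y(t)=(0,0,U(t)z_\pm)+o(1),\qquad t\to\pm\infty.
\]
Every $z_-\in\RR^{2n}$ occurs, and $z_+=Mz_-$ for a symplectic matrix $M$.
\item Among the potentials that satisfy (A) and (B) with given $\lambda,\omega_1,\ldots,\omega_n$, those with $S=\infty$ form a residual set in the $C^\infty$ topology.
\end{enumerate}
\end{lemma}

The {\it scattering matrix} $M$ is familiar from the deterministic theory of saddle-center loops \citep{lerman,mho,ragazzo}. We call the loop {\it reflectionless} if $I\circ M=I$. This holds, for instance, if $V$ is the sum of a function of $q^0$ and a function of the other coordinates.

\subsection{The tail chain}

Suppose that $\Gamma$ is a loop. Let $\TT$ be the closure of $\{U(t):t\in\RR\}$, which is a compact group. Let $\vol$ be Lebesgue measure on $\RR^{2n}$, scaled such that $\int e^{-I}\,d\vol=1$. Then $\vol\{I<v\}=v^n/n!$ for $v\ge0$. For $\Phi\in\TT$ and $v\in\RR$, put
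\begin{equation}
\label{eq:map}
  \Psi_v(z)=M\,\Phi\,U\big(-\lambda^{-1}\log|v-I(z)|\big)\,z,
\end{equation}
with $\Psi_v(z)=M\Phi z$ if $I(z)=v$. This is the leading part of the return map at energy $v$ studied in the papers just cited. It is a bijection of $\RR^{2n}$ and it preserves $\vol$, because the last factor shifts the angles of the oscillators by amounts that depend only on their actions.

Fix $\Delta>0$. Let $h_0$ be standard exponential, let $z_0$ have law $e^{-I}\,d\vol$, and let $h_0$, $z_0$ and $Y$ be independent. The {\it tail chain} is given by
\begin{equation}
\label{eq:chain}
  E_j=h_0+I(z_0)+Y_j,\qquad z_{j+1}=\Psi_{E_j}(z_j),\qquad h_j=E_j-I(z_j),\qquad j\ge0.
\end{equation}
In units of $\eps$, the variable $E_j$ is the total energy at the $j$th visit to the saddle, and $h_j$ is the part available for crossing it. A particle that has entered the well is therefore trapped with probability
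\begin{equation}
\label{eq:kappa}
  \kappa(\Delta,\Phi)=\PP[h_j<0\text{ for all }j\ge1].
\end{equation}

The sequence $(h_j)$ is in general not a random walk, so the Wiener--Hopf method that leads to \eqref{eq:mm} does not apply to it. The shift invariance of \eqref{eq:Q} provides a substitute. For $v=(v_j)\in\RR^\ZZ$, the recursion $z_{j+1}=\Psi_{v_j}(z_j)$ defines every $z_j$, $j\in\ZZ$, as a function of $z_0$. Put $C_j(v)=\{z_0:I(z_j)<v_j\}$.

\begin{lemma}
\label{lem:union}
The function $\kappa(\Delta,\Phi)$ is continuous in $\Phi$ and real-analytic in $\Delta\in(0,\infty)$. Moreover,
\begin{equation}
\label{eq:union}
  \kappa(\Delta,\Phi)=\Upsilon(\Delta)\int_0^\infty\EE\Big[\vol\Big(\bigcup_{j\in\ZZ}C_j(x+Y)\Big)\,\Big|\,Y_j<0\text{ for all }j\ne0\Big]e^{-x}\,dx\;\ge\;\Upsilon(\Delta).
\end{equation}
\end{lemma}

\section{Low-temperature theory}
\label{sec:theory}

We first treat the turnover regime (Section~\ref{sec:turnover}) and then deduce a bound for all weaker frictions (Section~\ref{sec:weak}). The friction $\gamma$ is a function of $\eps$, and limits refer to $\eps\to0$.

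\subsection{Friction of the order of the temperature}
\label{sec:turnover}

Let $\mathcal W=\{x:q\in W,\ H(x)<0\}$ be the well in phase space.

\begin{theorem}
\label{theo:main}
Suppose that (A), (B) and (C) hold and that $\gamma/\eps\to\delta\in(0,\infty)$. Put $\kappa_\eps=1$ if $S=\infty$, and otherwise
\[
  \kappa_\eps=\kappa(\delta S,\Phi_\eps),\qquad\Phi_\eps=U\big(\lambda^{-1}\log(c_*^2/\eps)\big).
\]
Then, uniformly for $x$ in compact subsets of $\mathcal W$,
\begin{equation}
\label{eq:main}
  \EE_x[\tau^j]=(1+o(1))\,\frac{j!}{(\kappa_\eps k_\eps)^j},\qquad j=1,2,\ldots
\end{equation}
In particular, $\kappa_\eps k_\eps\tau$ converges in distribution to a standard exponential variable.
\end{theorem}

For a generic potential, the limit does not depend on $\delta$. A diagonal argument thus gives the following consequence.

\begin{corollary}
If $S=\infty$, there is a choice of $\gamma=o(\eps)$ for which $k_\eps\EE_{(m,0)}[\tau]\to1$.
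\end{corollary}

\subsection{Weaker friction}
\label{sec:weak}

The next result holds however fast the friction tends to zero. Let $\mu_D$ be the probability measure on $D\times\RR^d$ with density proportional to $e^{-H/\eps}$. For a loop, put
\[
  w(M)=\int e^{-\min(I,\,I\circ M)}\,d\vol.
\]
The quadratic forms $I$ and $I\circ M$ have the same determinant, so $I\circ M\ge I$ forces $I\circ M=I$. Hence $w(M)\ge1$, with equality if and only if the loop is reflectionless.

\begin{theorem}
\label{theo:weak}
Suppose that (A), (B) and (C) hold and that $\gamma=o(\eps)$. Then
\[
  \liminf_{\eps\to0}\frac{1/\EE_{\mu_D}[\tau]}{(\gamma/\eps)\,k_\eps}\ge
  \begin{cases}S\,w(M)&\text{if }S<\infty,\\ \infty&\text{if }S=\infty.\end{cases}
\]
\end{theorem}

The energy diffusion formula can therefore hold only for a reflectionless loop. For a generic potential, it fails whatever finite constant is put in the place of $S$.

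\begin{remark}
For $\gamma=o(\eps)$, we obtain a lower bound on the rate and not its exact asymptotics. Theorem~\ref{theo:weak} confirms, without an ergodic hypothesis, the prediction of \citet{bb} that the rate is typically of larger order than in one dimension. It does not establish their exponent $d$.
\end{remark}

\section{Behavior of the transmission coefficient}
\label{sec:kappa}

In this section, $\Gamma$ is a loop. For a symplectic matrix $G$, put
\[
  \theta(G)=\int e^{-(I+I\circ G)/2}\,d\vol.
\]
By the Cauchy--Schwarz inequality, $\theta(G)\le1$, with equality if and only if $I\circ G=I$.

\subsection{Comparison with the one-dimensional formula}

\begin{theorem}
\label{theo:compare}
If the loop is reflectionless, then $\kappa(\Delta,\Phi)=\Upsilon(\Delta)$ for all $\Delta$ and $\Phi$. Otherwise, $\Upsilon(\Delta)<\kappa(\Delta,\Phi)<1$ for all $\Delta$ and $\Phi$. In both cases, uniformly in $\Phi$,
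\begin{equation}
\label{eq:large}
  \lim_{\Delta\to\infty}\frac{1-\kappa(\Delta,\Phi)}{1-\Upsilon(\Delta)}=\theta(M).
\end{equation}
\end{theorem}

Together with Theorem~\ref{theo:main}, this shows that transition state theory is exact in the turnover regime if and only if $\Gamma$ is not a loop.

\subsection{Oscillation of the prefactor}

The particle spends a time of about $\lambda^{-1}\log(1/\eps)$ near the saddle at each visit. The transverse oscillators rotate meanwhile, and their phase affects the energy that they absorb on the next excursion. This effect survives the thermal average.

\begin{theorem}
\label{theo:osc}
Let $d=2$ and suppose that the loop is not reflectionless. Then $\Phi\mapsto\kappa(\Delta,\Phi)$ is not constant, except possibly for $\Delta$ in a bounded set without accumulation points in $(0,\infty)$. If $\delta S$ lies outside this set, $\kappa_\eps$ is a nonconstant function of $\log\eps$ with period $\pi\lambda/\omega_1$. In the setting of Theorem~\ref{theo:main}, the prefactor $e^{V(m)/\eps}\EE_x[\tau]$ then has no limit.
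\end{theorem}

\section{Application}
\label{sec:application}

Consider the generalized H\'enon--Heiles potential
\[
  V(x,y)=-\frac{x^2}2+\frac{x^3}3+\frac12\Big(\omega^2+\frac{\alpha(\alpha+1)}6\,x\Big)y^2,\qquad\omega>0,\ \alpha\ge0.
\]
Conditions (A) and (B) hold with $\lambda=1$, $W=\{V<0,\,x>0\}$ and $m=(1,0)$. By symmetry, the unstable orbit stays on the $x$-axis. It is the loop $x(t)=\frac32\operatorname{sech}^2(t/2)$, for which $S=6/5$ and $c_*^2=72$. The action does not depend on $\alpha$, so \eqref{eq:mm} would give the coefficient $\Upsilon(6\delta/5)$ for the whole family.

In the variable $s=t/2$, the transverse linearized equation is
\[
  y''+\{4\omega^2+\alpha(\alpha+1)\operatorname{sech}^2s\}\,y=0.
\]
This is a Schr\"odinger equation with a P\"oschl--Teller potential. By \eqref{eq:theta} below, $\theta(M)$ is the modulus of its transmission amplitude, which is classical \citep[\S25]{ll}:
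\[
  \theta(M)^2=\frac{\sinh^2(2\pi\omega)}{\sinh^2(2\pi\omega)+\sin^2(\pi\alpha)}.
\]
The Mel'nikov--Meshkov formula is thus correct for this potential if and only if $\alpha$ is an integer. For any other $\alpha$, it underestimates the rate at every $\delta$, and the energy diffusion formula does so whenever $\gamma=o(\eps)$. Outside a discrete set of values of $\delta$, the prefactor then oscillates with period $\pi/\omega$ in $\log\eps$.

\section{Proofs}
\label{sec:proofs}

The generator of \eqref{eq:sde} is $L=L_0+\gamma L_1$, where
\[
  L_0=p\cdot\nabla_q-\nabla V\cdot\nabla_p,\qquad L_1=\eps\,\nabla_p\cdot\nabla_p-p\cdot\nabla_p.
\]
We write $R(q,p)=(q,-p)$. The letters $c$ and $C$ denote positive constants that do not depend on $\eps$.

Two consequences of (A) and (B) will be used repeatedly. Near each point of $\overline W\setminus\{0\}$, the sets $\{V<0\}$ and $\{V\le0\}$ coincide with $W$ and $\overline W$. Near the origin, $\{V\le0\}$ lies in a double cone $\{|q|\le C|q^0|\}$, and $\overline W$ is its part in $\{q^0\ge0\}$.

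\begin{proposition}
\label{prop:coord}
Near the origin, there are $C^4$ coordinates $(\xi,\eta,\zeta)$, equal to \eqref{eq:linear} up to $O(|x|^2)$, such that
\begin{gather}
  L_0\xi=(\lambda+O(|x|))\,\xi,\qquad L_0\eta=(-\lambda+O(|x|))\,\eta,\qquad L_0\zeta=J\zeta+O(|x||\zeta|+|\xi\eta|),\label{eq:field}\\
  H=-\xi\eta\,(1+O(|x|))+I(\zeta)\,(1+O(|x|)).\label{eq:H}
\end{gather}
\end{proposition}

\begin{proof}
By the invariant manifold theorem \citep{kelley}, there are locally invariant $C^4$ center-stable and center-unstable manifolds, tangent to the corresponding eigenspaces. They contain the stable and the unstable curve, respectively. Subtract their graph functions from $\xi$ and $\eta$, so that they become $\{\xi=0\}$ and $\{\eta=0\}$. The two curves are then $\{\xi=0,\,\zeta=\sigma_1(\eta)\}$ and $\{\eta=0,\,\zeta=\sigma_2(\xi)\}$. Replacing $\zeta$ by $\zeta-\sigma_1(\eta)-\sigma_2(\xi)$ turns them into the $\eta$-axis and the $\xi$-axis. The invariance of the two hyperplanes and the two axes gives \eqref{eq:field}.

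An orbit on the $\eta$-axis is asymptotic to a nonzero multiple of $e^{-\lambda t}$. Along it, a solution $y$ of the linearized flow which is tangent to $\{\xi=0\}$ satisfies
\[
  \dot y_\zeta=(J+O(e^{-\lambda t}))\,y_\zeta,\qquad\dot y_\eta=(-\lambda+O(e^{-\lambda t}))\,y_\eta+O(e^{-\lambda t})\,y_\zeta.
\]
Since $U$ is bounded, it follows that
\begin{equation}
\label{eq:asympt}
  y_\zeta(t)=U(t)z_++O(e^{-\lambda t}|z_+|),\qquad y_\eta(t)\to0,\qquad t\to\infty,
\end{equation}
where $z_+$ is an invertible linear function of the initial value of $y_\zeta$. Now $dH(y)$ is constant in time, and it tends to zero because $y$ is bounded. Hence both $H$ and $\partial_\zeta H$ vanish on the $\eta$-axis. The same argument, in reversed time, applies to the $\xi$-axis.

By Taylor's formula, each of $H(\xi,0,\zeta)$, $H(0,\eta,\zeta)$ and $H(0,0,\zeta)$ thus equals $I(\zeta)+O(|x||\zeta|^2)$. The mixed difference $H(\xi,\eta,\zeta)-H(\xi,0,\zeta)-H(0,\eta,\zeta)+H(0,0,\zeta)$ equals $-\xi\eta(1+O(|x|))$. This proves \eqref{eq:H}.
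\end{proof}

From now on, $(\xi,\eta,\zeta)$ are the coordinates of Proposition~\ref{prop:coord}.

\begin{proof}[Proof of Lemma~\ref{lem:orbit}]
(i) As $H=0$ on $\Gamma$, the position $q_\Gamma$ stays in $\{V\le0\}\setminus\{0\}$, and hence in $\overline W\setminus\{0\}$. In particular, $p_\Gamma$ has bounded first and second derivatives. If $S<\infty$, this implies $p_\Gamma\to0$ and then $\dot p_\Gamma\to0$. So $V(q_\Gamma)$ and $\nabla V(q_\Gamma)$ tend to zero, and $\Gamma$ is a loop by (B). Conversely, a loop eventually has $\xi=0$ by \eqref{eq:field}, and then $\zeta=0$ by \eqref{eq:H}. It ends on the positive $\eta$-axis and converges at the exact rate $e^{-\lambda t}$. Thus $S<\infty$, and a time shift makes the constants at the two ends equal.

(ii) If $y$ is bounded as $t\to-\infty$, then $dH(y)=0$. By \eqref{eq:H}, the kernel of $dH$ is the tangent space of $\{\eta=0\}$ along the $\xi$-axis, and that of $\{\xi=0\}$ along the $\eta$-axis. Hence \eqref{eq:asympt} and its analogue at $-\infty$ apply, and every $z_-$ occurs. If $z_-=0$, then $y$ is a multiple of $\dot\Gamma$ and $z_+=0$. So $M$ is well defined. It is symplectic because the linearized flow is.

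(iii) The potentials in question form an open subset of a closed affine subspace of $C^\infty(\RR^d)$. If $\Gamma$ is a loop, then $t\mapsto R\Gamma(-t)$ is a time shift of $\Gamma$, so $p_\Gamma$ has a zero. In no case does $p_\Gamma$ have two zeros, as $\Gamma$ would then be periodic. For this part, normalize time by $\xi(\Gamma(t))\sim e^{\lambda t}$ as $t\to-\infty$. The potentials for which $p_\Gamma$ has no zero in $(-\infty,N]$ form an open set, and it suffices to show that this set is dense.

Suppose that $p_\Gamma(t_*)=0$ and put $q_*=q_\Gamma(t_*)$. Choose a unit vector $u$ orthogonal to $\nabla V(q_*)\ne0$ and a smooth bump function $\chi\ge0$ with $\chi(0)=1$. Add to $V$ the function
\[
  s\,\chi\big((q-q_*)/\rho\big)\;u\cdot(q-q_*).
\]
For small $\rho$, the orbit meets its support only while $|t-t_*|=O(\rho^{1/2})$, and there $u\cdot(q_\Gamma-q_*)=O(\rho^2)$. The derivative of $p_\Gamma(t_*)$ with respect to $s$ at $s=0$ is therefore $-c_\rho u+O(\rho^{3/2})$, with $c_\rho\ge c\rho^{1/2}$. For small $\rho$, this vector is linearly independent of $\dot p_\Gamma(t_*)=-\nabla V(q_*)$. So $(t_*,0)$ is an isolated zero of the momentum as a function of $(t,s)$, and for small $s\ne0$ there is no zero in $(-\infty,N]$.
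\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:union}]
For $i\le0\le j$, the density of $(v_i,\ldots,v_j)$ under $Q$ is
\begin{equation}
\label{eq:density}
  e^{-(v_i+v_j)/2}\prod_{l=i}^{j-1}\frac1{\sqrt{4\pi\Delta}}\exp\Big\{-\frac\Delta4-\frac{(v_{l+1}-v_l)^2}{4\Delta}\Big\}.
\end{equation}
This verifies that $Q$ is shift invariant. In the tail chain, $h_j\ne0$ almost surely, since for $j\ge1$ it is Gaussian given the past. The pair $(E_0,z_0)$ has law $e^{-v}\1(I(z)<v)\,dv\,d\vol(z)$. Hence
\[
  \kappa(\Delta,\Phi)=\int\vol\Big(C_0\setminus\bigcup_{j>0}C_j\Big)\,dQ.
\]

For $Q$-almost every $v$, we have $v_j\to-\infty$ as $|j|\to\infty$. So only finitely many $C_j$ are nonempty, and the maximum of $v$ is attained at an index $j^*(v)$, which is unique almost everywhere. The set $C_j(v_{\cdot+i})$ is the image of $C_{j+i}(v)$ under the volume-preserving bijection $z_0\mapsto z_i$. Split the integral according to $\{j^*=-i\}$ and shift by $i$ to get
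\[
  \kappa(\Delta,\Phi)=\sum_{i\in\ZZ}\int_{\{j^*=0\}}\vol\Big(C_i\setminus\bigcup_{j>i}C_j\Big)\,dQ=\int_{\{j^*=0\}}\vol\Big(\bigcup_{j\in\ZZ}C_j\Big)\,dQ.
\]
By the Sparre Andersen--Spitzer identity \citep[Section~XII.7]{feller},
\[
  \PP[Y_j<0\text{ for all }j\ne0]=\exp\Big\{-2\sum_{j\ge1}j^{-1}\PP[Y_j>0]\Big\}=\Upsilon(\Delta).
\]
This gives the equality in \eqref{eq:union}. The inequality follows by keeping only $C_0$, whose volume is $x^n/n!$.

Next, write $1-\kappa=\sum_{j\ge1}\varrho_j$, where
\begin{equation}
\label{eq:rho}
  \varrho_j=\PP[h_1<0,\ldots,h_{j-1}<0,\ h_j>0]=\int\vol\Big((C_0\cap C_j)\setminus\bigcup_{0<i<j}C_i\Big)\,dQ.
\end{equation}
The last integrand does not involve $\Delta$ and is at most $\1(v_0>0,\,v_j>0)\,v_0^n/n!$. By \eqref{eq:density}, $\varrho_j$ extends analytically to $\operatorname{Re}\Delta>0$, with
\begin{equation}
\label{eq:rhobound}
  |\varrho_j|\le2^{n+1}\big\{e^{-\operatorname{Re}\Delta/4}(\cos\arg\Delta)^{-1/2}\big\}^j.
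\end{equation}
The series thus converges uniformly in $\Phi$, and uniformly in a complex neighborhood of each $\Delta>0$. Finally, each $\varrho_j$ is continuous in $\Phi$, because $h_i\ne0$ almost surely.
\end{proof}

We turn to the diffusion. Since $\tau$ is not affected, we assume that $V(q)=|q|^2$ outside a large ball. The Gibbs measure $\mu(dx)=Z^{-1}e^{-H(x)/\eps}dx$ is then an invariant probability measure, and the stationary process has the same law as $(RX_{-t})_{t\in\RR}$; see \citet[Section~2.2.3]{lrst}. Until the end of the proof of Theorem~\ref{theo:main}, we assume that $\gamma/\eps\to\delta\in(0,\infty)$ and that $\eps$ is small.

For $0<b<-V(m)$, let $A_b=\{x\in\mathcal W:H(x)\le-b\}$. Fix such a $b$, put $A=A_b$, and let $\tau_A$ be the hitting time of $A$.

\begin{proposition}
\label{prop:well}
There are constants $K_0$ and $C$ with the following properties.
\begin{enumerate}[(i)]
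\item We have $\sup_x\EE_x[\tau\wedge\tau_A]\le C\eps^{-2}$ and $\sup_x\EE_x[\tau]<\infty$.
\item Let $x\in\mathcal W$ and $H(x)\le-K\eps$ with $K>K_0$. With probability at least $1-Ce^{-K/2}$, the process started at $x$ reaches $A$ before $H$ reaches $-K_0\eps$.
\item For $x\in A_b$, the probability of leaving $A_{b/2}$ by time $t$ is at most $C(1+t)e^{-b/(4\eps)}$.
\item There is a time $s_\eps=e^{o(1/\eps)}$ such that $\sup_{x,x'\in A}\|\PP_x[X_{s_\eps}\in\cdot\,]-\PP_{x'}[X_{s_\eps}\in\cdot\,]\|_{\mathrm{TV}}\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $N=|p|^2+|\nabla V|^2$ and $F=H/\eps+a_0\,p\cdot\nabla V$. Then
\begin{align*}
  LF&=-\frac\gamma\eps|p|^2+\gamma d+a_0\big(p\cdot\nabla^2V\,p-|\nabla V|^2-\gamma\,p\cdot\nabla V\big),\\
  \gamma\eps|\nabla_pF|^2&=\frac\gamma\eps\,|p+a_0\eps\nabla V|^2.
\end{align*}
For a small constant $a_0>0$, we obtain on $\overline D\times\RR^d$ that
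\begin{equation}
\label{eq:lyap}
  LF\le2e^{-F/2}Le^{F/2}=LF+\tfrac12\gamma\eps|\nabla_pF|^2\le-cN+C\eps.
\end{equation}

(i) The right-hand side of \eqref{eq:lyap} is not negative near the saddle, so we add a correction. Let $\psi=\log(K_1^2\eps^2+\xi^2)$ and $u=\xi/(K_1\eps)$. By \eqref{eq:field},
\[
  L\psi=\frac{2\lambda u^2}{1+u^2}+\frac{\gamma}{\eps K_1^2}\,\frac{1-u^2}{(1+u^2)^2}+O(|x|+\eps).
\]
For large $K_1$, this is at least $c$ on a fixed neighborhood $\mathcal N$ of the origin. Let $\chi$ be a cutoff function that equals one on $\mathcal N$ and is supported in the coordinate chart. Then $|L(\chi\psi)|\le C\log(1/\eps)$. On $\overline D\times\RR^d$, the function $N$ is bounded away from zero outside $A\cup\mathcal N$. So for large $K_2$, we have $L(F-K_2\eps\chi\psi)\le-\eps$ outside $A$. It follows that $\EE_x[\tau\wedge\tau_A]\le C(1+|p|^2)\eps^{-2}$.

Integrating \eqref{eq:sde} twice shows that $\tau>1$ implies $|p_0+\sqrt{2\gamma\eps}\int_0^1B_t\,dt|\le C$. Hence $\PP_x[\tau\le1]\ge1/2$ if $|p|$ exceeds a constant, and $\inf_x\PP_x[\tau\le1]>0$ for each $\eps$. In particular, $\PP_x[\tau\wedge\tau_A\le C\eps^{-2}]\ge1/2$ for all $x$. Both claims follow from the Markov property.

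(ii) On $\mathcal W\setminus A$, we have $N\ge c|H|$. For large $K_0$, the process $e^{F(X_t)/2}$ is thus a supermartingale until $H$ leaves $(-b,-K_0\eps)$. This happens in finite time by (i). Since $F-H/\eps$ is bounded on $\mathcal W$, optional stopping gives the claim.

(iii) On $A_{b/2}$, the right-hand side of \eqref{eq:lyap} is positive only within $C\sqrt\eps$ of $x_m=(m,0)$. So $Le^{F/2}\le Ce^{V(m)/(2\eps)}\le Ce^{-b/(2\eps)}$ on $A_{b/2}$, while $e^{F/2}\ge ce^{-b/(4\eps)}$ on its boundary. Apply optional stopping again.

(iv) Put $\tilde F=F-V(m)/\eps$. On $A_{b/4}$, the functions $\eps\tilde F$, $N$ and $|x-x_m|^2$ are comparable, so $L\tilde F\le-c\eps\tilde F+C\eps$. Combine this with (iii) for $b/2$ and with Markov's inequality. From every point of $A_{b/2}$, the process lies at time $\eps^{-2}$ in a ball $\mathcal B=\{|x-x_m|\le C\sqrt\eps\}$ with probability at least $1/2$.

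Now let $x\in\mathcal B$ and $t_1=\eps^{-1/2}$. Let $m+f(t)$ be the position of the frictionless oscillator with force $-\nabla^2V(m)(q-m)$, started at $x$. Let $\vartheta$ be a smooth function that equals one near $0$ and zero near $1$. The path $m+\vartheta(t/t_1)f(t)$ solves the oscillator equation with an extra force of size $O(\sqrt\eps/t_1)$, and it ends at rest at $m$. Add the noise $\sqrt{2\gamma\eps}\,dB$ to this forced linear equation, and call the solution $X'$. The law $\rho$ of $X'_{t_1}$ does not depend on $x$, and $\EE|X'_t-x_m|^4\le C\eps^2$ for $t\le t_1$.

The drifts of $X'$ and $X$ differ by $O(\sqrt\eps/t_1+\gamma|p|+|q-m|^2)$, in the momentum component only. By Girsanov's theorem, the relative entropy of $\rho$ with respect to $\PP_x[X_{t_1}\in\cdot\,]$ is at most
\[
  C\eps^{-2}\,(\eps/t_1+t_1\eps^2)\le C\eps^{-1/2}.
\]
Let $\varphi_x$ be the density with respect to $\rho$ of the absolutely continuous part of the latter law. Then $\int(\log\varphi_x)^-\,d\rho\le C\eps^{-1/2}+1$. By Jensen's inequality,
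\[
  \int\min(\varphi_x,\varphi_{x'})\,d\rho\ge\exp(-C\eps^{-1/2}),\qquad x,x'\in\mathcal B.
\]
Two copies started in $A_{b/2}$ can thus be coupled so as to agree at time $\eps^{-2}+t_1$ with probability at least $\frac14\exp(-C\eps^{-1/2})$. Make $\lceil\exp(\eps^{-2/3})\rceil$ successive attempts. By (iii), copies started in $A$ stay in $A_{b/2}$ throughout, with probability tending to one.
\end{proof}

The next two propositions follow the particle past the saddle and along the unstable orbit. Such a splitting is customary for noisy saddle points; see, e.g., \citet{bakhtin}. Put
\[
  \ell=\log(1/\eps),\qquad r=\ell^{-2},
\]
and write $\xi_t=\xi(X_t)$, and similarly for $\eta$ and $\zeta$. Both propositions concern families of starting points indexed by $\eps$. By the strong Markov property, they also apply after stopping times at which the hypotheses hold in probability. We will use that, by It\^o's formula,
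\begin{equation}
\label{eq:energy}
  d\,\frac{H(X_t)}\eps=\Big(\gamma d-\frac\gamma\eps|p_t|^2\Big)dt+\sqrt{2\gamma/\eps}\;p_t\cdot dB_t.
\end{equation}

\begin{proposition}
\label{prop:local}
Suppose that $\eps\ll|\xi_0|\ll r$, $|\eta_0|\le3r/2$, $\xi_0\eta_0=O(\eps)$ and $\zeta_0=O(\sqrt\eps)$. Let $\sigma$ be the exit time from $\{|\xi|<r,\,|\eta|<2r,\,|\zeta|<r\}$. Then, uniformly in $t\le\sigma$,
\begin{equation}
\label{eq:local}
\begin{aligned}
  \xi_t&=\xi_0e^{\lambda t}(1+o_P(1)),&\qquad\eta_t&=\eta_0e^{-\lambda t}(1+o_P(1))+O_P(\eps\ell),\\
  \zeta_t&=U(t)\zeta_0+o_P(\sqrt\eps),&H(X_t)&=H(X_0)+o_P(\eps).
\end{aligned}
\end{equation}
With probability tending to one, $\xi_\sigma=r\operatorname{sign}\xi_0$. Moreover, $\sigma=\lambda^{-1}\log(r/|\xi_0|)+o_P(1)$ and $\eta_\sigma=O_P(\eps\ell^2)$.
\end{proposition}

\begin{proof}
We work up to time $\sigma\wedge(2\ell/\lambda)$. For each coordinate $f$, we have $df(X_t)=L_0f(X_t)\,dt+dK^f_t$, where $K^f$ has drift and diffusion coefficients of size $O(\eps)$. By \eqref{eq:field},
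\[
  \xi_t=e^{\Lambda_t}\Big(\xi_0+\int_0^te^{-\Lambda_s}\,dK^\xi_s\Big),\qquad\Lambda_t=\lambda t+O(r\ell)=\lambda t+o(1).
\]
The integral is $O_P(\eps)$ uniformly in $t$, by Doob's inequality. As $|\xi_0|\gg\eps$, this gives the first estimate. It also shows that $\sigma<2\ell/\lambda$ with probability tending to one.

Next, $\sup_t|K^\eta_t|=O_P(\eps\ell)$. The difference $\eta_t-K^\eta_t$ solves a linear differential equation with coefficient $-\lambda+O(r)$ and forcing $O(|K^\eta_t|)$, which gives the second estimate. In particular, $\sup_t|\xi_t\eta_t|=O_P(\eps)$. Hence
\[
  U(-t)\zeta_t=\zeta_0+\int_0^tO(r|\zeta_s|)\,ds+O_P(\eps\ell),
\]
and Gronwall's lemma gives the third estimate. The fourth follows from \eqref{eq:energy}, because $\int|p_t|^2\,dt=O(r^2\ell)$. The remaining claims are consequences of \eqref{eq:local}.
\end{proof}

Let $-T$ be the time at which $\Gamma$, on its way out along the $\xi$-axis, reaches $\xi=r$. Then $T=O(\log\ell)$. For a loop, $T=\lambda^{-1}\log(c_*/r)+o(1)$ and $\eta(\Gamma(T))\sim r$.

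\begin{proposition}
\label{prop:global}
Suppose that $\xi_0=r$, $\eta_0=O(\eps\ell^2)$ and $\zeta_0=O(\sqrt\eps)$. Let $T'$ be a fixed time or, if $\Gamma$ is a loop, let $T'=T$. Put $S'=\lim\int_{-T}^{T'}|p_\Gamma|^2\,dt$. Then
\begin{equation}
\label{eq:shadow}
  \sup_{t\le T+T'}|X_t-\Gamma(t-T)|=O_P(\eps^{1/2}\ell^C),
\end{equation}
and $\{H(X_{T+T'})-H(X_0)\}/\eps$ converges in distribution to $N(-\delta S',2\delta S')$. In the case $T'=T$,
\begin{equation}
\label{eq:scatter}
  \zeta_{2T}=U(T)\,M\,U(T)\,\zeta_0+o_P(\sqrt\eps).
\end{equation}
If instead $\xi_0=-r$, then $\PP[\tau<\tau_A]\to1$.
\end{proposition}

\begin{proof}
The Hamiltonian vector field has bounded first and second derivatives. Over a time $O(\log\ell)$, Gronwall's lemma therefore loses only a factor $\ell^C$, while friction and noise contribute $O_P(\eps\ell)$. This gives \eqref{eq:shadow}. Its analogue for $\Gamma^{\mathrm{out}}$, together with (C), gives the last claim. By \eqref{eq:shadow}, replacing $p_t$ by $p_\Gamma(t-T)$ in \eqref{eq:energy} causes an error $o_P(1)$, and the normal limit follows.

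Let $y$ solve the linearized flow along $\Gamma$, with $y(-T)=(0,0,\zeta_0)$ in the chart. In the original coordinates, $X_0=\Gamma(-T)+y(-T)+O(\eps\ell^2)$. A second application of Gronwall's lemma gives $X_{2T}=\Gamma(T)+y(T)+O_P(\eps\ell^C)$. The solution $y$ is tangent to $\{\eta=0\}$ at time $-T$. By \eqref{eq:asympt} at both ends, $y_\zeta(T)=U(T)MU(T)\zeta_0+O(r|\zeta_0|)$, which proves \eqref{eq:scatter}.
\end{proof}

Consider now the stationary process $(X_t)_{t\in\RR}$. A {\it passage} is a time interval that starts with $X_t\in A$, ends with $q_t\notin D$, and has neither property in its interior. Let $\nu$ be the mean number of passages per unit time. We count passages at a surface through the saddle, as in the reactive flux method \citep{chandler}.

\begin{proposition}
\label{prop:flux}
We have $\nu=(1+o(1))\,\kappa_\eps k_\eps\,\mu(A)$.
\end{proposition}

\begin{proof}
If $S<\infty$, then by Lemma~\ref{lem:union} it suffices to argue along sequences for which $\Phi_\eps$ converges to some $\Phi\in\TT$.

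\emph{Step 1: counting crossings.} Fix a small $r_1>0$, such that in particular the ball $\{|q|\le r_1\}$ lies in $D\cap\{V>-b\}$. Put $\Sigma_a=\{q:q^0=a,\ |q|\le r_1\}$. The set $\{V\le0\}$ is the union of $\overline W$ and a closed set that meets $\overline W$ only at the origin. For small $b'>0$, a path in $\overline D\cap\{V\le b'\}$ stays close to this union, so it can move from one part to the other only through the ball. Hence every passage along which $V\le b'$ meets $\Sigma_a$ for all $a\in(0,\eps)$.

Recall the area formula: for $f\in C^1$ and Borel $g\ge0$,
\[
  \int\sum_{t:f(t)=a}g(t)\,da=\int g(t)\,|f'(t)|\,dt.
\]
Take $f(t)=V(q_t)$ and levels in $(b'/2,b')$. This shows that the passages along which $V$ exceeds $b'$ have intensity $O(Z^{-1}e^{-b'/(2\eps)})$. Next take $f(t)=q^0_t$ and levels $a\in(0,\eps)$, and count the first visit to $\Sigma_a$ within each passage. By the Markov property and time reversal,
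\begin{equation}
\label{eq:rice}
  \nu=\frac1\eps\int_{\{0<q^0<\eps,\ |q|\le r_1\}}|p^0|\,f^-(x)\,f^+(Rx)\,\mu(dx)+O(Z^{-1}e^{-c/\eps}),
\end{equation}
where
\[
  f^+(x)=\PP_x[\tau<\tau_A],\qquad f^-(x)=\PP_x[\tau_A<\tau,\ q_t\notin\Sigma_{q^0}\text{ for }0<t\le\tau_A].
\]

We parametrize $x$ by $q^0=\eps a'$, $p^0=\pm\sqrt{2\eps h_0}$ and $(q^i,p^i)_{i\ge1}=\sqrt\eps\,U(t_0)z_0$. Here $t_0=\lambda^{-1}\log(c_*/\sqrt{\eps h_0})$ for a loop, and $t_0=0$ otherwise. Fix $a'\in(0,1)$, $h_0>0$ and $z_0$. Then $\xi_0\sim-\eta_0\sim\pm\sqrt{\eps h_0}$. If $p^0<0$, Propositions~\ref{prop:local} and~\ref{prop:global} give $f^+(x)\to1$, so that $f^-(x)\to0$. If $p^0>0$, they give $f^+(Rx)\to1$. It remains to find the limit of $f^-(x)$ for $p^0>0$.

\emph{Step 2: avoiding the surface.} The following statements hold with probability tending to one. During the first stay near the saddle, \eqref{eq:local} gives
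\[
  \sqrt2\,p_t^0=\xi_t-\eta_t+O(|X_t|^2)>0,
\]
so the position does not return to $\Sigma_{q^0}$. Consider next a stay that starts with $\xi$ and $\eta$ positive and $\xi\eta$ of exact order $\eps$. There, \eqref{eq:local} shows that
\[
  \sqrt2\,\lambda q_t^0=\xi_t+\eta_t+O(|X_t|^2)
\]
is positive and of order at least $\sqrt\eps$, so $\Sigma_{q^0}$ is not met. Finally, $q_\Gamma([-T,T'])$ lies in $\overline W$, at distance at least $cr$ from $\Sigma_{q^0}$. By \eqref{eq:shadow}, the surface is not met along $\Gamma$ either. On none of these pieces does the process reach $A$ or leave $D$.

\emph{Step 3: the case of a loop.} Let $\sigma_0$ be the end of the first stay. Given the end $\sigma_{j-1}$ of a stay with exit at $\xi=r$, let the next stay last from $\sigma_{j-1}+2T$ until the exit time $\sigma_j$. Put
\[
  E^\eps_j=H(X_{\sigma_{j-1}+2T})/\eps,\qquad z_j^\eps=U(-T)\,\zeta_{\sigma_{j-1}+2T}/\sqrt\eps,\qquad h_j^\eps=E_j^\eps-I(z_j^\eps).
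\]
We show by induction that these variables converge jointly in distribution to the chain \eqref{eq:chain} with $\Delta=\delta S$ and the given $(h_0,z_0)$, up to the first $j\ge1$ with $h_j>0$.

By Propositions~\ref{prop:local} and~\ref{prop:global}, the conditional law of each energy increment, given the preceding steps, converges to $N(-\Delta,2\Delta)$. Since $\sigma_0+T=t_0+o_P(1)$, equation \eqref{eq:scatter} gives
\[
  z_1^\eps=MU(2t_0)z_0+o_P(1)=M\Phi_\eps U(-\lambda^{-1}\log h_0)z_0+o_P(1).
\]
Suppose that convergence holds up to step $j$, and recall that $h_j\ne0$ almost surely. At time $\sigma_{j-1}+2T$, we have $\eta=r(1+o_P(1))$ by \eqref{eq:shadow}. Then \eqref{eq:H} gives $\xi=-(\eps/r)(h_j^\eps+o_P(1))$, so Proposition~\ref{prop:local} applies. If $h_j^\eps>0$, the exit is at $\xi=-r$, and then $\tau<\tau_A$, with probability tending to one. If $h_j^\eps<0$, the exit is at $\xi=r$, and
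\[
  \sigma_j-\sigma_{j-1}=2T+\lambda^{-1}\log\frac{r^2}{\eps|h_j^\eps|}+o_P(1)=\lambda^{-1}\log\frac{c_*^2}{\eps|h_j^\eps|}+o_P(1).
\]
By \eqref{eq:local} and \eqref{eq:scatter}, $z_{j+1}^\eps=MU(\sigma_j-\sigma_{j-1})z_j^\eps+o_P(1)$. This matches \eqref{eq:map} and completes the induction.

On $\Sigma_{q^0}$, we have $V\ge-C\eps^2$. So this surface is not met while $H\le-K_0\eps$. By Step 2 and Proposition~\ref{prop:well}(ii), for all $j$ and all large $K$,
\begin{align*}
  \limsup f^-(x)&\le\PP[h_1<0,\ldots,h_j<0\mid h_0,z_0],\\
  \liminf f^-(x)&\ge(1-Ce^{-K/2})\,\PP[h_1<0,\ldots,h_j<0,\ E_j<-K\mid h_0,z_0].
\end{align*}
Let $j\to\infty$ and then $K\to\infty$. Since $E_j\to-\infty$, we obtain $f^-(x)\to\PP[h_j<0\text{ for all }j\ge1\mid h_0,z_0]$.

\emph{Step 4: the case $S=\infty$.} For fixed $T'$, the variable $H(X_{\sigma_0+T+T'})/\eps$ is asymptotically normal with mean $h_0+I(z_0)-\delta S'$ and variance $2\delta S'$. At that time, the position is close to $q_\Gamma(T')\in\overline W\setminus\{0\}$, so it lies in $W$ if $H<0$. As $T'\to\infty$, we have $S'\to\infty$. Step 2 and Proposition~\ref{prop:well}(ii) now give $f^-(x)\to1$.

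\emph{Step 5: conclusion.} On the domain in \eqref{eq:rice}, $H/\eps$ converges to $h_0+I(z_0)$ and is at least $c(h_0+I(z_0))-1$. Further, $|p^0|\,dp^0=\eps\,dh_0$, and Lebesgue measure on $\RR^{2n}$ equals $(2\pi)^n(\omega_1\cdots\omega_n)^{-1}\vol$. Dominated convergence and Laplace's method yield
\[
  Z\nu\sim\kappa_\eps\,\frac{(2\pi)^n\eps^d}{\omega_1\cdots\omega_n},\qquad Z\mu(A)\sim\frac{(2\pi\eps)^d\,e^{-V(m)/\eps}}{(\det\nabla^2V(m))^{1/2}}.
\]
The ratio of the right-hand sides is $\kappa_\eps k_\eps$.
\end{proof}

To pass from $\nu$ to the escape time, we use a renewal identity. It is a version of the Hill relation, studied for the Langevin process by \citet{lrr}.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Every compact subset of $\mathcal W$ lies in $A=A_b$ for some $b$. For Borel $g$ with $0\le g\le1$, put $\mathcal Gg(x)=\EE_x\int_0^\tau g(X_t)\,dt$, and let $\bar u=\sup_x\mathcal G1(x)$. By Proposition~\ref{prop:well}(i) and (iii),
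\begin{equation}
\label{eq:ubar}
  e^{c/\eps}\le\bar u\le\sup_A\mathcal G1+C\eps^{-2}<\infty.
\end{equation}
The Markov property gives
\[
  \big|\mathcal Gg(x)-\EE_x[\mathcal Gg(X_{s_\eps})]\big|\le s_\eps+\bar u\,\PP_x[\tau\le s_\eps].
\]
By parts (iii) and (iv) of the same proposition, the oscillation of $\mathcal Gg$ over $A$ is therefore $o(\bar u)$.

Since $\bar u<\infty$, the stationary process leaves $D$ at arbitrarily large positive and negative times. Let $\alpha_j$ be the times at which it first reaches $A$ after having been outside $D$, and let $\beta_j$ be the next exit from $D$. Each interval $[\alpha_j,\beta_j]$ contains exactly one passage, so the $\alpha_j$ have intensity $\nu$. By stationarity and the strong Markov property,
\[
  \EE\Big[g(X_0)\,\1\Big(0\in\bigcup_j[\alpha_j,\beta_j)\Big)\Big]
  =\EE\sum_{j:\,0\le\alpha_j<1}\int_{\alpha_j}^{\beta_j}g(X_t)\,dt=\nu\int\mathcal Gg\,d\mu^*
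\]
for a probability measure $\mu^*$ on $A$. For $g=1$ and for $g=\1_A$, the left-hand side lies between $\mu(A)$ and $\mu(D\times\RR^d)$. These two are asymptotically equivalent by (C). Together with \eqref{eq:ubar} and Proposition~\ref{prop:flux}, this gives
\begin{equation}
\label{eq:sup}
  \bar u\sim\inf_A\mathcal G\1_A\sim\frac{\mu(A)}\nu\sim\frac1{\kappa_\eps k_\eps}.
\end{equation}
Kac's moment formula reads $\EE_x[\tau^j]=j!\,\mathcal G^j1(x)$. On $A$, we have $(\inf_A\mathcal G\1_A)^j\le\mathcal G^j1\le\bar u^j$, and \eqref{eq:main} follows. The method of moments gives the limit law.
\end{proof}

The next proof rests on the principle that a stronger antisymmetric drift decreases the quadratic form of the resolvent; see, e.g., \citet{dlp} for elliptic diffusions. We include a short argument that covers the present case.

\begin{proof}[Proof of Theorem~\ref{theo:weak}]
Fix $\eps$. Let $g=\1(q\in D)$ and $\phi=c_0+K\1(q\notin\overline D)$, with $c_0,K>0$. For $a>0$, put
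\[
  u_a(x)=\gamma\EE_x\int_0^\infty\exp\Big\{-\gamma\int_0^t\phi(X_s)\,ds\Big\}g(X_t)\,dt,\qquad\gamma=1/a,
\]
and let $\Pi(a)=\langle g,u_a\rangle$, with the inner product of $L^2(\mu)$. On $C_c^\infty$, the operator $\mathcal S=\phi-L_1$ is symmetric and nonnegative, and $L_0$ is antisymmetric. For smooth $V$, the space $C_c^\infty$ is a core for $L$ in $L^2(\mu)$ \citep[Section~5.2]{hn}. By the Feynman--Kac formula, there are thus sequences $f_a$ in $C_c^\infty$ with $f_a\to u_a$ and $g_a=(\mathcal S-aL_0)f_a\to g$ in $L^2(\mu)$. Antisymmetry and the Cauchy--Schwarz inequality give
\[
  a'\langle g_a,f_{a'}\rangle+a\langle g_{a'},f_a\rangle=(a+a')\langle\mathcal Sf_a,f_{a'}\rangle\le(a+a')\big(\langle g_a,f_a\rangle\langle g_{a'},f_{a'}\rangle\big)^{1/2}.
\]
In the limit, this becomes
\[
  \big(\Pi(a')^{1/2}-\Pi(a)^{1/2}\big)\big(a'\,\Pi(a')^{1/2}-a\,\Pi(a)^{1/2}\big)\le0.
\]
Hence $\Pi$ is nonincreasing. Let $K\to\infty$ and then $c_0\to0$. With $\bar\tau$ the exit time from $\overline D$, we find that $\gamma\EE_{\mu_D}\int_0^{\bar\tau}g(X_t)\,dt$ is nondecreasing in $\gamma$.

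Choose $D'\supset\overline D$ which also satisfies (C). The last integral lies between $\tau$ and the exit time from $D'$. Fix $\delta>0$ and apply \eqref{eq:sup} to $D'$ with friction $\delta\eps$. Since $\gamma\le\delta\eps$ eventually,
\[
  \gamma\EE_{\mu_D}[\tau]\le(1+o(1))\,\frac{\delta\eps}{\kappa_\eps k_\eps}.
\]
The lower limit in the theorem is therefore at least $1/\delta$ if $S=\infty$, and at least $\inf_\Phi\kappa(\delta S,\Phi)/\delta$ otherwise.

It remains to let $\delta\to0$. For a loop, keep only $C_0\cup C_1$ in \eqref{eq:union}. The map $M^{-1}\Psi_{v_0}$ preserves both $I$ and $\vol$, so
\begin{equation}
\label{eq:two}
  \vol\big(C_0(v)\cup C_1(v)\big)=\vol\big(\{I<v_0\}\cup\{I\circ M<v_1\}\big).
\end{equation}
As $\Delta\to0$, the conditioning event in \eqref{eq:union} has probability $\Upsilon(\Delta)\sim\Delta$, while $\PP[|Y_1|>s]=o(\Delta)$ for each $s>0$. Thus $Y_1\to0$ in conditional probability. By Fatou's lemma,
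\[
  \liminf_{\Delta\to0}\ \inf_\Phi\frac{\kappa(\Delta,\Phi)}\Delta\ge\int_0^\infty\vol\{\min(I,I\circ M)<x\}\,e^{-x}\,dx=w(M).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:compare}]
If $I\circ M=I$, then $C_j(v)=\{I<v_j\}$. The union in \eqref{eq:union} equals $C_0$, and $\kappa=\Upsilon$. Otherwise, $I\circ M<I$ on some open cone, since the two forms have the same determinant. The volume in \eqref{eq:two} then exceeds $\vol(C_0)$ whenever $v_0>0$ and $v_1/v_0$ is close enough to one. Such values have positive weight in \eqref{eq:union}, so $\kappa>\Upsilon$.

By \eqref{eq:density} and \eqref{eq:rho},
\[
  \varrho_1=\frac{e^{-\Delta/4}}{\sqrt{4\pi\Delta}}\iint e^{-(v_0+v_1)/2-(v_1-v_0)^2/(4\Delta)}\vol\{I<v_0,\ I\circ M<v_1\}\,dv_0\,dv_1.
\]
This is positive, so $\kappa<1$, and it does not depend on $\Phi$. As $\Delta\to\infty$, the integral tends to $4\theta(M)$. By \eqref{eq:rhobound}, $\sum_{j\ge2}\varrho_j=O(e^{-\Delta/2})$. Since $1-\Upsilon(\Delta)\sim2(\pi\Delta)^{-1/2}e^{-\Delta/4}$ by \eqref{eq:mm}, we obtain \eqref{eq:large}.
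\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:osc}]
Identify $\RR^2$ with $\mathbb C$ through $z=(\omega_1q^1+ip^1)/\sqrt2$. Then $I(z)=|z|^2$ and $U(s)z=e^{-i\omega_1s}z$. A symplectic matrix acts as $Gz=G_1z+G_2\bar z$, with $|G_1|^2-|G_2|^2=1$. Its singular values are $|G_1|\pm|G_2|$, so a Gaussian integration gives
\begin{equation}
\label{eq:theta}
  \theta(G)=1/|G_1|.
\end{equation}
By assumption, $M_2\ne0$. The periodic function
\[
  f(s)=\theta(MU(s)M)=\big|M_1^2e^{-i\omega_1s}+|M_2|^2e^{i\omega_1s}\big|^{-1}
\]
is therefore not constant.

We evaluate $\varrho_2$ at $\Phi=U(s+(2\lambda)^{-1}\log\Delta)$. In \eqref{eq:rho}, use $z=z_1$ as the variable of integration and substitute $v_1=I(z)-\sqrt\Delta\,y$ with $y>0$. Writing $a_i=(I(z)-v_i)/\sqrt\Delta$, we get
\[
  4\pi\sqrt\Delta\,e^{\Delta/2}\varrho_2=\int e^{-(v_0+v_2)/2}\,e^{-(y-a_0)^2/4-(y-a_2)^2/4}\,dy\,dv_0\,dv_2\,d\vol(z).
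\]
The domain is given by $y>0$, $v_0>I(M^{-1}z)$ and $v_2>I(MU(s-\lambda^{-1}\log y)z)$, and it does not depend on $\Delta$. As $\Delta\to\infty$, the second factor converges to $e^{-y^2/2}$ in $L^1(dy)$, and its integral never exceeds $\sqrt{2\pi}$. The first factor is integrable over $\{v_0>I(M^{-1}z),\,v_2>0\}$. By dominated convergence,
\[
  \pi\sqrt\Delta\,e^{\Delta/2}\varrho_2\to\tilde f(s)=\int_0^\infty f(s-\lambda^{-1}\log y)\,e^{-y^2/2}\,dy.
\]
Each Fourier coefficient of $\tilde f$ is the corresponding coefficient of $f$ times a number of the form
\[
  \int_0^\infty y^{-i\beta}e^{-y^2/2}\,dy=2^{-(1+i\beta)/2}\int_0^\infty t^{(1-i\beta)/2-1}e^{-t}\,dt,\qquad\beta\in\RR.
\]
Euler's gamma function has no zeros, so $\tilde f$ is not constant.

Recall that $\varrho_1$ does not depend on $\Phi$, and that $\sum_{j\ge3}\varrho_j=O(e^{-3\Delta/4})$ by \eqref{eq:rhobound}. Hence $\kappa(\Delta,\cdot)$ is nonconstant for all large $\Delta$. Choose $\Phi$ and $\Phi'$ such that $\kappa(\cdot,\Phi)-\kappa(\cdot,\Phi')$ is not identically zero. By Lemma~\ref{lem:union}, the zeros of this difference do not accumulate in $(0,\infty)$.

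Finally, replacing $\Phi$ by $\Phi U(\pi/\omega_1)=-\Phi$ changes only the signs of the $z_j$. So $\kappa_\eps$ has period $\pi\lambda/\omega_1$ in $\log\eps$. Since $\Phi_\eps$ runs through all of $\TT$ infinitely often as $\eps\to0$, the last assertion follows from Theorem~\ref{theo:main}.
\end{proof}

\end{document}
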